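\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\mI}{\mathcal I}
\newcommand{\mC}{\mathcal C}
\newcommand{\mM}{\mathcal M}
\newcommand{\mV}{\mathcal V}
\newcommand{\bb}{\mathsf b}
\newcommand{\hP}{\hat P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\uT}{u^{\perp}}
\newcommand{\uL}{u^{\parallel}}
\newcommand{\lip}[1]{\|#1\|_{\mathrm L}}
\newcommand{\kn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\zm}[1]{\langle\!\langle#1\rangle\!\rangle}

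\title{Diffusion in a critical random drift of arbitrary compressibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Brownian motion in a Gaussian random drift with critical long-range correlations, which has both a divergence-free and a gradient component. For small but fixed disorder we prove a quenched invariance principle and identify the effective diffusivity. In dimensions $d\geq3$ it behaves like $(\log t)^\theta$, where the explicit exponent $\theta\leq1/2$ varies continuously with the compressibility and can have either sign. In $d=2$ it converges, and as the disorder vanishes its limit tends to the ratio of the intensities of the two components. This confirms predictions from the 1980s. The proof isolates the bubble diagrams of a perturbative expansion and iterates them in an induction over scales. It needs no invariant measure.
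\end{abstract}

\noindent{\small\textit{Keywords.} Diffusion in random environment; scaling critical models; anomalous diffusion.}

\noindent{\small\textit{MSC classification.} Primary: 60K37. Secondary: 60F17, 82B28.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The subject of this paper is a Brownian particle in a frozen random drift:
\begin{equation}\label{e:sde}
\mathrm dX_t=\lambda\, b(X_t)\ud t+\mathrm dW_t\;,\qquad X_0=0\in\RR^d\;,\quad d\geq2\;.
\end{equation}
Here $W$ is a standard Brownian motion, $\lambda>0$ is a coupling constant, and $b$ is an independent, stationary, centred Gaussian vector field with covariance
\begin{equation}\label{e:cov}
\mC(x)=\EE[b(x)\otimes b(0)]=\int_{\RR^d}e^{i\xi\cdot x}\big(\alpha\,\Pi^\perp(\xi)+\beta\,\Pi^\parallel(\xi)\big)\,\vartheta(\xi)\,\frac{|\xi|^{2-d}\ud\xi}{|S^{d-1}|}\;,
\end{equation}
where $\Pi^\parallel=\xi\otimes\xi/|\xi|^2$ and $\Pi^\perp=I-\Pi^\parallel$. The ultraviolet cut-off is $\vartheta(\xi)=\int_{|\xi|}^\infty|\hat\varphi(r)|^2r^{d-1}\ud r$, for a smooth radial function $\varphi$ supported in the ball of radius $1/2$ and normalised so that $\vartheta(0)=1$.

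Thus $b$ is the sum of a divergence-free field of intensity $\alpha$ and an independent gradient field of intensity $\beta$. In the plane these are the curl and the gradient of two regularised Gaussian free fields. The model is scaling critical: apart from the cut-off, $Lb(L\,\cdot)$ has the law of $b$, so the drift competes with the noise at every scale.

Equation \eqref{e:sde} is a standard model of transport in disordered media \cite{BG}, and its behaviour was predicted by one-loop renormalisation in the 1980s. In the plane three regimes were found \cite{AN,FFQSS,KLY}. The diffusivity grows like $\sqrt{\log t}$ if $\beta=0$, and it decays like a power of $t$ if $\alpha=0$. If both components are present, the particle should be diffusive again. In higher dimensions the ratio $\beta/\alpha$ should not be renormalised, which leads to continuously varying exponents \cite{BCGL,HK}.

Much is now known in the two extreme cases. For $\beta=0$ and $d=2$, increasingly sharp superdiffusive bounds were obtained in \cite{TV,CHT,CMOW}. Armstrong, Bou-Rabee and Kuusi then proved a quenched invariance principle for critical divergence-free drifts in all dimensions \cite{ABK1}, and treated slightly supercritical ones \cite{ABK2}. They recently obtained a subdiffusive scaling limit for a particle in a log-correlated potential \cite{ABK3}, which is the case $\alpha=0$. In all these works the invariant measure is explicit, and the generator can be written in divergence form.

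When $\alpha\beta>0$ no such measure is known. The multiscale arguments that do without one \cite{BK,SZ,BZ,BB} assume short-range correlations and $d\geq3$, so that the disorder decays like a power of the scale. To our knowledge, the mixed long-range case has remained open. We settle it at weak disorder in every dimension.

We say that the \emph{quenched invariance principle holds with diffusivity $\mathsf D(t)$} if, for almost every $b$, the process $(X_{st}/\sqrt{t\,\mathsf D(t)})_{s\geq0}$ converges in law in $C([0,\infty);\RR^d)$ to a standard Brownian motion as $t\to\infty$.

\begin{theorem}\label{thm:high}
Let $d\geq3$, $\alpha>0$ and $\beta\geq0$. For all sufficiently small $\lambda>0$ the quenched invariance principle holds with diffusivity
\[
\mathsf D(t)=c_\lambda\Big(\frac{4(d-1)}{d}\,\alpha\lambda^2\log t\Big)^{\theta}\;,\qquad \theta=\frac12\Big(1-\frac{\beta}{(d-1)\alpha}\Big)\;,
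\]
where $c_\lambda>0$ is deterministic and $c_\lambda\to1$ as $\lambda\to0$.
\end{theorem}

The particle is therefore superdiffusive for $\beta<(d-1)\alpha$, subdiffusive for $\beta>(d-1)\alpha$, and diffusive exactly at the threshold. In the plane the dynamics generates an additional marginal coupling, and the answer is different.

\begin{theorem}\label{thm:two}
Let $d=2$ and $\alpha,\beta>0$. For all sufficiently small $\lambda>0$ the quenched invariance principle holds with the constant diffusivity
\[
\mathsf D=c_\lambda\,\frac\alpha\beta\;,
\]
where $c_\lambda>0$ is deterministic and $c_\lambda\to1$ as $\lambda\to0$.
\end{theorem}

At weak disorder, any fixed proportion of one component thus destroys the anomalous diffusion caused by the other. Moreover $\mathsf D$ tends to $\alpha/\beta$ as $\lambda\to0$, and not to the molecular value $1$.

Our starting point is the analysis of the four-dimensional Anderson model by Gabriel and Rosati \cite{GR}. They sort Feynman diagrams by scale and observe that the linear divergences vanish by symmetry. The leading logarithms then come from nested bubbles, which can be summed by inserting one bubble at a time. Their result concerns a formal series with a coupling that vanishes logarithmically. Deng and Shen \cite{DS} made it non-perturbative, in the same scaling, by expanding to logarithmic order.

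Here $\lambda$ is fixed, so no single expansion reaches all scales. We expand over a window of scales whose ratio is a large power of the inverse effective coupling. In such a window, the scale decomposition and the symmetry cancellation of \cite{GR} bound every order up to logarithms, and the maximum principle controls the remainder. Only one bubble has to be evaluated exactly, since the induction over windows does the nesting. The bubbles now have different signs. They also renormalise the Laplacian, which does not happen in \cite{GR}. The resulting flow equations are those of the physics papers cited above, and our contribution is their proof.

Several other ideas are borrowed. Propagating a smoothed distance to the heat kernel, together with a separate estimate on traps, goes back to \cite{BK,SZ}. Replacing bad regions by the free kernel is a device of \cite{BZ,BB}. Adding the field one range of scales at a time is central to \cite{CMOW,ABK1}.

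Both theorems need $\lambda$ to be small in terms of $d,\alpha,\beta,\varphi$, whereas \cite{ABK1} has no such restriction for $\beta=0$. We do not treat strong disorder, supercritical correlations, or convergence of moments.

\subsection*{Outline of the paper}
Section~\ref{s:setup} defines the coarse-grained kernels and the running couplings. Section~\ref{s:main} states three propositions and deduces both theorems from them. We bound the expansion in Section~\ref{s:exp} and evaluate the bubbles in Section~\ref{s:bub}. Sections~\ref{s:trap} and~\ref{s:good} deal with the rare regions where the expansion fails.

\subsection*{Notation}
We write $B(x,r)$ for the closed Euclidean ball and $\langle x\rangle=1+|x|$. For a vector field, $\lip h=\|h\|_\infty+\mathrm{Lip}(h)$. The same norm \emph{on} a convex set is that of the restriction. Composing with the projection onto the set extends the restriction to $\RR^d$ without increasing the norm. Kernels $Y(x,\mathrm dy)$ act on functions by integration in $y$, and $\id$ is the function $x\mapsto x$. The symbols $\PP,\EE$ refer to $b$, on a complete probability space. Constants $c,C$ may change between lines, but never depend on $\lambda$ or on the scale.

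\section{Scales, coarse-grained kernels and running couplings}\label{s:setup}

\subsection{Shells and scales}
Write $b=\sum_{j\geq1}b_j$, where the \emph{shells} $b_j$ are independent and have covariance \eqref{e:cov} with $\vartheta$ replaced by
\[
\vartheta(2^{j-1}\xi)-\vartheta(2^j\xi)=|\xi|^d\int_{2^{j-1}}^{2^j}|\hat\varphi(r\xi)|^2r^{d-1}\ud r\;.
\]
This covariance is smooth, is supported in $B(0,2^j)$, and has integral zero. The law of $2^jb_j(2^j\cdot)$ is isotropic and does not depend on $j$, and its Lipschitz norm on a unit ball has Gaussian tails. The covariance $\mC^J$ of $\sum_{j\leq J}b_j$ satisfies
\begin{equation}\label{e:decay}
|\nabla^m\mC^J(x)|\leq C_m\langle x\rangle^{-2-m}\;,\qquad 0\leq J\leq\infty\;.
\end{equation}

Let $a=2|\theta|+1$ if $d\geq3$ and $a=1$ if $d=2$. A constant $A=A(d,\alpha,\beta)$ is fixed in Section~\ref{s:main}. We then choose $K$ large, next $p$ large, and finally $\lambda$ small. Set $L_0=T_0=1$ and
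\[
\gamma_n=(\lambda^{-2}+\log L_n)^{-1}\;,\quad \ve_n=\gamma_n^{4/9}\;,\quad R_n=(\log\ve_n)^2\;,\quad \eta_n=\ve_n^{2a+2}\;.
\]
The effective disorder at scale $n$ will have variance of order $\gamma_n$, and $\ve_n$ is a slightly generous bound on its size. Let $\ell_n$ be the least power of two above $\ve_n^{-K}$. With $\sigma_n$ defined in \eqref{e:couplings} below, put
\[
L_{n+1}=\ell_nL_n\;,\qquad T_{n+1}=N_nT_n\;,\qquad N_n=\lfloor\ell_n^2/\sigma_n^2\rfloor\;.
\]
Note that $\ve_{n+1}/\ve_n$ is close to one. We drop the index $n$ when it is fixed.

A quantity is \emph{polynomial} if it is bounded by a fixed power of $1/\ve$, and \emph{negligible} if it is $O(\ve^m)$ for every $m$. An event is negligible if its probability is. We use two further conventions.
\begin{itemize}
\item $x\lessapprox y$ means $|x|\leq\ve^{-C}y$ with $C$ depending only on $d$ and $a$. Since $K$ is large, any factor $\ell^{-c}$ below outweighs such a loss.
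\item $F\prec y$ means $\|F\|_{L^q(\PP)}\leq C_{q,\kappa}\,\ve^{-\kappa}y$ for all $q<\infty$ and $\kappa>0$. This relation absorbs powers of $R$ and of $\log\ell$. It is stable under products and under maxima of polynomially many terms. It implies $|F|\leq\ve^{-\kappa}y$ outside a negligible event.
\end{itemize}

\subsection{Kernels and couplings}
At scale $n$ let $\omega=\sum_{2^j\leq L}b_j$. For a vector field $h$, consider the diffusion $X$ with drift $\lambda(\omega+L^{-1}h(\cdot/L))$ and set $Z_t=X_{tT}/L$. Unless stated otherwise, lengths and times are measured in the units of $Z$, in which $\omega$ has range of dependence one.

Let $P^h$ be the transition kernel of $Z$ at time one. Let $Q^h(x,\cdot)$ be the law of $Z$, started at $x$ and stopped at time one or on reaching $\partial B(x,R)$, whichever comes first. Its drift is $\bb^h(x)=\int(y-x)Q^h(x,\mathrm dy)$. We set
\[
h^J=\sum_{L<2^j\leq2^JL}L\,b_j(L\,\cdot)\;.
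\]
This field is independent of $\omega$ and has covariance $\mC^J$. The choice $h=h^\infty$ gives \eqref{e:sde}.

Adding a field $k$ to $h$ multiplies the law of $Z$ by the stochastic exponential of $\Xi\int k(Z)\cdot\mathrm dW$, where $\Xi=\lambda\sqrt T/L$. Hence $Q^h(x,\cdot)$ is smooth in $h$, and for every $\omega$ and $h$
\begin{equation}\label{e:girsanov}
\big\|D_h^mQ^h(x,\cdot)[k_1,\dots,k_m]\big\|_{\rm TV}\leq C_m\,\Xi^m\prod_{i=1}^m\sup_{B(x,R)}|k_i|\;.
\end{equation}
We will combine this with Taylor's inequality
\begin{equation}\label{e:interp}
\|\Phi'(0)\|\leq t^{-1}\|\Phi(t)-\Phi(0)\|+t\sup_{[0,t]}\|\Phi''\|\;.
\end{equation}

Let $\partial$ denote the derivative in $h$ in the directions of constant fields. For $\bb=\bb^{h^\infty}$ define
\begin{equation}\label{e:couplings}
\begin{gathered}
\sigma_n^2=\frac1d\,\EE\int|y|^2Q^{h^\infty}(0,\mathrm dy)\;,\qquad \mu_nI=\EE\,\partial\bb(0)\;,\\
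g_nI=\int\big(\EE[\bb(x)\otimes\bb(0)]-\mu_n^2\,\mC(x)\big)\ud x\quad\text{if }d=2\;,
\end{gathered}
\end{equation}
and $g_n=0$ if $d\geq3$. The matrices are scalar by isotropy. By Lemma~\ref{l:cov} the last integral converges and $g_n\geq0$. Thus $\mu_n$ is a mobility, and $g_n$ is the variance of the white noise generated by the smaller scales. The diffusivity and the running couplings are
\[
D_n=\frac{\sigma_n^2L_n^2}{T_n}\;,\quad w_n=\frac{4\mu_n^2}{\sigma_n^4}\;,\quad \zeta_n=\frac{2g_n}{\pi\sigma_n^4}\;,\quad \uT_n=\alpha w_n+\zeta_n\;,\quad \uL_n=\beta w_n+\zeta_n\;.
\]
At $n=0$ we have $\omega=0$ and $\Xi=\lambda$. Expanding about $h=0$ with \eqref{e:girsanov} gives $D_0=1+o(1)$ and $w_0=4\lambda^2(1+o(1))$ as $\lambda\to0$. Lemma~\ref{l:cov} gives $\zeta_0=o(\lambda^2)$.

\subsection{Good points}
Let $G_s$ be the Gaussian kernel with covariance $\sigma^2sI$, and let $G_0$ be the identity. We compare kernels on functions that are almost constant at very short distances. Put
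\[
[f]_x=\sup_{|y-x|\leq1}|f(y)-f(x)|+\eta^{-1}\sup_{|y-x|\leq\eta^5}|f(y)-f(x)|\;,\qquad \|f\|=\|f\|_\infty+\sup_x[f]_x\;.
\]
Then $[f]_x\leq2\,\mathrm{Lip}(f)$ and $\|f\|\leq C\eta^{-1}\|f\|_\infty$. For a kernel $Y$ define
\[
\kn Y_{s,x}=\sup_{\|f\|\leq1}\big(|Yf(x)|+\sqrt{s\vee1}\,[Yf]_x\big)\;,\qquad \kn Y_s=\sup_{|x|\leq1}\kn Y_{s,x}\;.
\]
In particular $\kn{G_s}_s\leq C$, and $G_s$ is a contraction for $\|\cdot\|$.

\begin{definition}\label{d:good}
A point $x$ is \emph{good} at scale $n$ if the following hold for all $h,h'$ with $\lip h,\lip{h'}\leq R$.
\begin{enumerate}
\item[(G1)] Started at $x$, the process $Z$ reaches $\partial B(x,R)$ by time one with probability at most $e^{-R^{2/3}}$.
\item[(G2)] $\kn{Q^h-G_1}_{1,x}\leq\ve$.
\item[(G3)] $\kn{Q^h-Q^{h'}}_{1,x}\leq\ve\lip{h-h'}$.
\end{enumerate}
Otherwise $x$ is \emph{bad}.
\end{definition}

The bound in (G1) is negligible. Because the conditions are uniform in $h$, they depend only on $\omega$ in $B(x,R+1)$. This is how we recover independence in spite of the long-range correlations.

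\section{Proof of the main results}\label{s:main}

Our induction hypothesis $(\mathrm H_n)$ consists of the bounds
\begin{gather}
|\sigma_n^2-1|\leq\ve_n\;,\qquad w_n+\zeta_n\leq A\gamma_n\;,\qquad \Xi_n\leq\ve_n^{-a}\;,\label{e:Ha}\\
\PP\big(B(0,1)\text{ contains a point that is bad at scale }n\big)\leq\ve_n^p\;.\label{e:Hb}
\end{gather}
The first proposition, proved in Section~\ref{s:bub}, gives the evolution of the couplings.

\begin{proposition}[One-loop flow]\label{p:flow}
Assume $(\mathrm H_n)$. Then
\[
|\sigma_{n+1}^2-1|+|\log(D_{n+1}/D_n)|\leq\ve_n^{3/2}\;,\qquad |w_{n+1}-w_n|+|\zeta_{n+1}-\zeta_n|\leq\gamma_n^{1.2}\;.
\]
Moreover, for $m=n+1$,
\begin{align}
\log(D_{m+1}/D_m)&=\tfrac1d\big((d-1)\uT_m-\uL_m\big)\log\ell_m+O(\gamma_m^{1.2})\;,\label{e:flowD}\\
w_{m+1}-w_m&=-\tfrac{2(d-1)}d\,\uT_mw_m\log\ell_m+O(\gamma_m^{2.2})\;,\label{e:floww}\\
\zeta_{m+1}-\zeta_m&=\big(\tfrac12\uT_m\uL_m-\uT_m\zeta_m\big)\log\ell_m+O(\gamma_m^{2.2})\qquad(d=2)\;.\label{e:flowz}
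\end{align}
\end{proposition}

The second, proved in Section~\ref{s:good}, says that bad points stay rare.

\begin{proposition}[Good points]\label{p:good}
The bound \eqref{e:Hb} holds at scale $0$. If $(\mathrm H_0),\dots,(\mathrm H_n)$ hold, then it holds at scale $n+1$.
\end{proposition}

The third is proved in Section~\ref{s:exp}. Fix a metric for weak convergence on $C([0,\infty);\RR^d)$.

\begin{proposition}[Brownian approximation]\label{p:BM}
Assume $(\mathrm H_n)$. There is an event of probability at least $1-\ve_n^{p/2}$ on which the following holds. Let $H\geq1$ and $\nu>0$, and suppose that $\ve_n$ is small enough in terms of $H$ and $\nu$. Let $R^2\leq r\leq\ell^2$ and $|x|\leq Hr$. Let either $h=h^\infty$, or $h=h^J+k$ with $2^J\leq\ell^{10}$ and $\lip k\leq H/r$. Then the law of $(Z_{r^2s}/r)_{s\geq0}$ with $Z_0=x$ is within distance $\nu$ of that of a standard Brownian motion started at $x/r$.
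\end{proposition}

\subsection{Proofs of Theorems~\ref{thm:high} and~\ref{thm:two}}

We first prove $(\mathrm H_n)$ for all $n$. By Proposition~\ref{p:good} only \eqref{e:Ha} has to be checked. It holds at $n=0$, because $|\sigma_0^2-1|\prec\lambda$ and $\ve_0=\lambda^{8/9}$. By Proposition~\ref{p:flow}, the first step changes $D$, $w$ and the non-zero couplings among $\uT,\uL$ by factors $1+o(1)$ as $\lambda\to0$. All later steps obey \eqref{e:flowD}--\eqref{e:flowz} for as long as the hypotheses hold. We will use that
\begin{equation}\label{e:summable}
\sum_m\gamma_m^{1.2}\leq\sum_m(\lambda^{-2}+m)^{-1.2}\leq C\lambda^{0.4}\;,\qquad \sum_m\gamma_m\log\ell_m=\infty\;.
\end{equation}

\emph{The case $d\geq3$.} Put $c_*=2(d-1)\alpha/d$. While $w_m$ is comparable to $\gamma_m$, the flow equations give
\[
\frac1{w_{m+1}}-\frac1{w_m}=c_*\log\ell_m+O(\gamma_m^{0.2})\;,\qquad \log\frac{D_{m+1}w_{m+1}^\theta}{D_mw_m^\theta}=O(\gamma_m^{1.2})\;.
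\]
So $1/w_m$ stays within a factor two of $(4\lambda^2)^{-1}+c_*\log L_m$. This keeps $w_m$ comparable to $\gamma_m$ and determines $A$. By \eqref{e:summable}, $D_m$ stays within a factor two of $(4\lambda^2/w_m)^\theta$. Hence $\Xi_m^2=\lambda^2\sigma_m^2/D_m\leq C\lambda^2\gamma_m^{-|\theta|}\leq\ve_m^{-2a}$, and the induction closes. The same two equations show that, as $m\to\infty$,
\begin{equation}\label{e:Dhigh}
D_m\sim c_\lambda\,(4\lambda^2c_*\log L_m)^\theta\;,\qquad\text{with }c_\lambda\to1\text{ as }\lambda\to0\;.
\end{equation}

\emph{The case $d=2$.} Put $r_m=\uT_m/\uL_m$. While $\uT_m$ and $\uL_m$ are comparable to $\gamma_m$, the flow equations give
\begin{gather*}
\frac1{\uL_{m+1}}-\frac1{\uL_m}=\frac{r_m}2\log\ell_m+O(\gamma_m^{0.2})\;,\qquad
\log\frac{r_{m+1}}{r_m}=\frac{\uL_m}2(1-r_m)\log\ell_m+O(\gamma_m^{1.2})\;,\\
\log\frac{D_{m+1}r_{m+1}}{D_mr_m}=O(\gamma_m^{1.2})\;.
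\end{gather*}
The main term in the second equation moves $\log r_m$ towards zero without overshooting. So $|\log r_m|\leq|\log(\alpha/\beta)|+1$ by \eqref{e:summable}. The first equation then keeps both couplings comparable to $\gamma_m$, with constants depending only on $\alpha$ and $\beta$. This determines $A$, because $w_m,\zeta_m\geq0$. The third equation keeps $D_m$ bounded below, and the induction closes. Using \eqref{e:summable} again, $r_m\to1$ and $D_mr_m$ converges. Therefore
\begin{equation}\label{e:Dtwo}
D_m\to c_\lambda\,\alpha/\beta\;,\qquad\text{with }c_\lambda\to1\text{ as }\lambda\to0\;.
\end{equation}

\emph{Conclusion.} Since $\sum_n\ve_n^{p/2}<\infty$, almost surely the event of Proposition~\ref{p:BM} occurs for all large $n$. Every large $t$ lies in an interval $[R_n^4T_n,\ell_n^4T_n]$. Taking $r^2=t/T_n$ and using $\sigma_n\to1$, we find that $X_{t\,\cdot}/\sqrt{tD_n}$ converges to a standard Brownian motion. On this interval $\log t\sim2\log L_n$. The theorems now follow from \eqref{e:Dhigh} and \eqref{e:Dtwo}.\qed

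\section{The expansion to all orders}\label{s:exp}

From here on we assume $(\mathrm H_n)$. Define $J_*$ by $2^{J_*}=\ell^{10}$.

\subsection{Removing the bad points}
Let $\chi(x)$ be the minimum of $1$ and the distance from $x$ to the set of bad points. Let $\bar G(x,\cdot)$ be $G_1(x,\cdot)$ conditioned on $B(x,R)$, and put
\[
\delta^h=\chi\,(Q^h-\bar G)\;,\qquad \hP^h=\bar G+\delta^h\;.
\]
The kernel $\hP^h$ is Markov and has range $R$. It is equivariant under isometries, and $\hP^h(x,\cdot)$ depends only on $(\omega,h)$ in $B(x,R+2)$. If $h$ and $h'$ have norm at most $R$ on that ball, then (G2) and (G3) give
\begin{equation}\label{e:delta}
\kn{\delta^h}_{1,x}\leq C\ve\;,\qquad \kn{\delta^h-\delta^{h'}}_{1,x}\leq C\ve\lip{h-h'}\;,
\end{equation}
with the last norm taken on the ball. A superscript $J$ will mean $h=h^J$. It is negligible that $h^J$ has norm above $R/2$ on a given polynomial ball. So for $J\leq J_*$
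\begin{equation}\label{e:deltaJ}
\kn{\delta^J}_1+\kn{\partial\delta^J}_1\prec\ve\;,\qquad \kn{\delta^J-\delta^{J-1}}_1\prec\ve2^{-J}\;.
\end{equation}

Conditioning $G_t(x,\cdot)$ on $B(x,R\sqrt s)$, for $t\leq s$, changes it negligibly in total variation, and hence in all our norms. We do this without comment when a finite range is needed. In particular we identify $\hP^h$ with $G_1+\delta^h$. By stationarity, a $\prec$ bound on $\kn\cdot_s$ extends to the supremum of $\kn\cdot_{s,x}$ over any polynomial ball, so such bounds can be multiplied.

If $Y1=0$ and $Y$ has range $r\geq1$, we may subtract $f(x)$ from $f$ and restrict to a ball. This gives
\begin{equation}\label{e:local}
|Yf(x)|+\sqrt s\,[Yf]_x\leq Cr\kn Y_{s,x}\sup_{|y-x|\leq r+1}[f]_y\;.
\end{equation}
Let $V1=0$, with $V$ of range $R$. Summing $(t'\vee1)^{-1/2}$ and $(t\vee1)^{-1/2}(t'\vee1)^{-1/2}$, we deduce
\begin{equation}\label{e:sandwich}
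\kn{\textstyle\sum_{t+t'=s-1}Y_tVY'_{t'}}_s\leq CR\sqrt s\;\sup_{t<s}\kn{Y_t}_t\;\kn V_1\;\sup_{t<s}\kn{Y'_t}_t\;,
\end{equation}
where the norms on the right are suprema over the points involved. Finally, let
\[
\phi_s(x)=s^{-d/2}\exp\big(-c|x|/(R\sqrt s)\big)\;,
\]
where $c>0$ may decrease from one line to the next.

\subsection{Bounds on every order}

\begin{lemma}[Averaging]\label{l:avg}
Let $r,v\geq1$ be polynomial. For $J\leq J_*$ let $F^J(z)$ be real random variables depending only on $(\omega,h^J)$ in $B(z,CR\sqrt r)$. Suppose that $F^J(z)\prec\phi_v(z)$ and $F^J(z)-F^{J-1}(z)\prec\sqrt r\,2^{-J}\phi_v(z)$. Then
\[
\int\big(F^J(z)-\EE F^J(z)\big)\ud z\prec\sqrt{r/v}\;.
\]
\end{lemma}

\begin{proof}
Let $J_0\leq J$ be maximal with $2^{J_0}\leq\sqrt r$, and write $F^J=F^{J_0}+\sum_{J_0<j\leq J}(F^j-F^{j-1})$. Put $\varrho=\sqrt r$ for the first term and $\varrho=2^j$ for the others. Each term has range of dependence $CR\varrho$ and is $\prec(\sqrt r/\varrho)\phi_v$. Cut space into cubes of side $CR\varrho$, and sort them into $2^d$ classes of independent cubes. The triangle and Marcinkiewicz--Zygmund inequalities bound the centred integral of the term by
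\[
(\sqrt r/\varrho)\min\{1,(\varrho/\sqrt v)^{d/2}\}\leq\sqrt{r/v}\;,
\]
because $d\geq2$. There are at most $J_*+1\prec1$ terms.
\end{proof}

Let $Y$ be an equivariant kernel of polynomial total variation with $Y1=0$. Suppose that $Y(x,\cdot)$ is supported in $B(x,CR\sqrt r)$ and depends only on $(\omega,h)$ there. We say that $Y$ has \emph{size $S$ at time $r$} if
\[
\kn{Y^J}_r\prec S\;,\qquad\kn{Y^J-Y^{J-1}}_r\prec S\sqrt r\,2^{-J}\qquad(J\leq J_*)\;.
\]
By power counting, inserting $Y$ into a time interval of length $Mr$ should cost a factor $\sqrt M$. As in \cite{GR}, symmetry removes this divergence.

\begin{lemma}[Insertion]\label{l:insert}
If $Y$ has size $S$ at time $r$, and $s=Mr\leq\ell^5$ for an integer $M\geq1$, then
\[
\kn{\textstyle\sum_{t+t'=M-1}G_{tr}Y^JG_{t'r}}_s\prec S\;.
\]
\end{lemma}

\begin{proof}
We may assume $M\geq2$. The operator $G_{s-r}$ maps functions bounded by one to functions with Lipschitz constant $Cs^{-1/2}$. This handles the term $t'=0$ and, with \eqref{e:local}, the term $t=0$.

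In the other terms write $Y^J=\bar Y+Y^\circ$ with $\bar Y=\EE Y^J$. The kernel $\bar Y$ is an even convolution kernel of mass zero. It therefore commutes with $G$ and annihilates affine functions, so that $\|\bar YF\|_\infty\prec Sr\|\nabla^2F\|_\infty$. Its contribution $(M-2)G_{(s-r)/2}\bar YG_{(s-r)/2}$ has norm $\prec MSr/s=S$.

For $Y^\circ$, the bound \eqref{e:local} gives $Y^\circ G_{t'r}(z,y)\prec St'^{-1/2}\phi_{t'r}(z-y)$, and correspondingly for increments in $J$. Moreover
\[
\phi_{tr}(x-z)\phi_{t'r}(z-y)\leq C\phi_s(x-y)\phi_{(t\wedge t')r}(z-z_0)\quad\text{for some }z_0\in\{x,y\}\;.
\]
Apply Lemma~\ref{l:avg} to the integral over $z$, and then integrate over $y$. For $i\in\{0,1\}$ this gives
\begin{equation}\label{e:term}
\int\big|\nabla_x^i\,G_{tr}Y^\circ G_{t'r}(x,y)\big|\ud y\prec S\,(tr)^{-i/2}\,t'^{-1/2}(t\wedge t')^{-1/2}\;.
\end{equation}
The sum of the right side over $t$ is at most $CSs^{-i/2}\log M$. The left side has a polynomial Lipschitz constant in $x$, so a polynomial net suffices for the supremum over $x$.
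\end{proof}

The term of order $m$ in the expansion of $\hP^s$ is
\[
\mI_m(s)=\sum_{s_0+\dots+s_m=s-m}G_{s_0}\,\delta\,G_{s_1}\cdots\delta\,G_{s_m}\;,\qquad \mI_0(s)=G_s\;.
\]

\begin{proposition}\label{p:orders}
Fix $m\geq1$. Uniformly over integers $1\leq s\leq\ell^5$ and $J\leq J_*$, the kernel $\mI_m(s)$ has size $\ve^m$ at time $s$, and
\begin{equation}\label{e:remainder}
\kn{(\hP^J)^s-\textstyle\sum_{i<m}\mI_i^J(s)}_s\prec\ve^m\;.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $m$. The bound on increments follows from \eqref{e:deltaJ}, \eqref{e:sandwich} and
\[
\mI_m^J(s)-\mI_m^{J-1}(s)=\sum_{i+i'=m-1}\ \sum_{t+t'=s-1}\mI_i^J(t)\,(\delta^J-\delta^{J-1})\,\mI_{i'}^{J-1}(t')\;.
\]

To bound $\mI_m^J(s)$ itself, let first $s$ be a power of two. For $m=1$ apply Lemma~\ref{l:insert} with $r=1$. For $m\geq2$, sort the terms by the smallest dyadic time interval that contains all $m$ factors $\delta$. This plays the role of the root of a Hepp tree. We obtain
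\[
\mI_m(s)=\sum_{r=1,2,4,\dots,s/2}\ \sum_{t+t'=s/(2r)-1}G_{2rt}\,Y_r\,G_{2rt'}\;,\qquad Y_r=\sum_{i=1}^{m-1}\mI_i(r)\,\mI_{m-i}(r)\;.
\]
By induction $Y_r$ has size $\ve^m$ at time $2r$. Lemma~\ref{l:insert} applies to each of the $\log_2s$ values of $r$.

For general $s$, split the time interval according to the binary digits of $s$, with the largest block on the left. This writes $\mI_m(s)$ as a sum of at most $C(1+\log s)^m$ products. In each product all factors but at most $m$ are contractions $G_t$, and the leftmost factor supplies the gain $s^{-1/2}$ in the seminorm.

Finally,
\[
\hP^s=\sum_{i\leq m'}\mI_i(s)+\sum_{t+t'=s-1}\hP^t\,\delta\,\mI_{m'}(t')\;.
\]
Since $\hP$ is Markov, the last sum has norm $\prec s^{3/2}\eta^{-1}\ve^{m'}$. Taking $m'$ large proves \eqref{e:remainder}.
\end{proof}

\subsection{External fields and confinement}

\begin{lemma}\label{l:ext}
Outside a negligible event, the following holds for all $J\leq J_*$, all integers $1\leq s\leq\ell^5$, all $|x|\leq\ell^6$, and all $k$ with $\lip k\leq1\wedge R^3s^{-1/2}$. Let $h=h^J+k$ and $\hP=\hP^h$.
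\begin{enumerate}
\item[(i)] The norm of $h$ on $B(0,\ell^7)$ is at most $R$, and $\kn{\hP^s-G_s}_{s,x}\leq\ve^{0.9}$.
\item[(ii)] For $r\geq1$, the $\hP$-chain started at $x$ leaves $B(x,r)$ within $s$ steps with probability at most $C(sr^{-2}+\ve^{0.9})$.
\item[(iii)] For $s\geq R^2$ and $j\leq R^2$, it leaves $B(x,j\sqrt s)$ within $s$ steps with probability at most $Ce^{-cj}$. The same holds for $Z$ up to time $s$, provided that the bad points of $B(x,2j\sqrt s)$ lie in one ball of radius $12R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:remainder} we may assume that $\kn{(\hP^J)^s-G_s}_{s,x}\leq\ve^{0.95}$ on $B(0,\ell^7)$, for all $J$ and $s$. Write
\[
\hP^s-(\hP^J)^s=\sum_{t+t'=s-1}(\hP^J)^t(\delta^h-\delta^J)\hP^{t'}\;.
\]
By \eqref{e:delta}, \eqref{e:sandwich} and induction on $s$, this has norm at most $CR^4\ve$ on $B(0,\ell^7-3Rs)$. This proves (i), on a larger ball than stated.

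Testing (i) on a Lipschitz cut-off gives $\hP^t(y,B(y,r/2)^c)\leq C(sr^{-2}+\ve^{0.9})$ for all $t\leq s$. The strong Markov property at the exit time then gives (ii).

For (iii), divide the ball into concentric annuli of width $C_0\sqrt s$, with $C_0$ a large constant. By (ii), from near the middle of an annulus the chain stays in it for $s$ steps with probability at least $3/4$. By (G1), away from bad points $Z$ can be coupled with the chain, and moves by at most $R$ between integer times, up to a negligible probability. So $Z$ stays for time $s$ with probability at least $1/2$, in all annuli but at most two. Now use the strong Markov property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:BM}]
Discard the event of Lemma~\ref{l:ext}, the negligible event that $h^\infty-h^{J_*}$ has norm above $\ell^{-9}$ on $B(0,\ell^7)$, and the event that $B(0,\ell^6)$ contains a bad point. Their total probability is at most $C\ell^{6d}\ve^p\leq\ve^{p/2}$. The case $h=h^\infty$ is now included in the other one.

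It suffices to prove convergence along any sequence of admissible data with $\ve\to0$ and $x/r$ convergent. As above, $Z$ can be coupled with the $\hP$-chain for $Rr^2$ steps, up to distance $R=o(r)$. The finite-dimensional distributions converge by Lemma~\ref{l:ext}(i) and the Markov property. Tightness follows from (ii) and Aldous' criterion.
\end{proof}

\section{Exact contributions of the bubbles}\label{s:bub}

In this section $h=h^{J_*}$, and we omit this superscript. We write $\bb=\delta\,\id$ for the drift of $\hP$ and $\Gamma$ for its covariance. Let $q(x)=|x|^2$ and $\bb_N=\hP^N\id-\id$. In $d=2$ we use the non-negative bilinear form
\[
\zm{F,F'}=\sum_i\int\mathrm{Cov}\big(F_i(x),F_i'(0)\big)\ud x
\]
on stationary vector fields. Convolving one argument with a kernel multiplies the form by the mass of that kernel. For $\ell^2/2\leq N\leq\ell^5$ define
\[
\Sigma(N)=\frac{\EE\,\hP^Nq(0)}{dN}\;,\qquad \mM(N)I=\frac{\EE\,\partial\bb_N(0)}N\;,\qquad \mV(N)=\frac{\zm{\bb_N,\bb_N}}{2N^2}\;.
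\]
All statements about $\mV$ refer to $d=2$.

\subsection{Reduction to low orders}
Put $\varpi(s)=(1-s/N)_+$ and
\[
W_1=\bb\;,\qquad W_2=\sum_{s\geq0}\varpi(s+1)\,\delta G_s\bb\;,\qquad W_3=\sum_{s,s'\geq0}\varpi(s+s'+2)\,\delta G_s\delta G_{s'}\bb\;.
\]

\begin{lemma}\label{l:low}
We have $\Sigma(N)-\sigma^2\prec\ve^2$, $\mM(N)-\mu\prec\ve^2$ and $\mV(N)-g\prec\ve^3$. More precisely, up to errors $\prec\ve^3$, $\prec\ve^4$ and $\prec\ve^5$ respectively,
\begin{align*}
\Sigma(N)&=\sigma^2+\frac1d\sum_{s\geq0}\varpi(s+1)\,\EE\,\delta G_s\delta q(0)\;,\\
\mM(N)I&=\EE\,\partial(W_1+W_2+W_3)(0)\;,\\
\mV(N)&=\tfrac12\zm{W_1,W_1}+\zm{W_1,W_2}+\tfrac12\zm{W_2,W_2}+\zm{W_1,W_3}\;.
\end{align*}
\end{lemma}

\begin{proof}
Use \eqref{e:remainder} at an order so high that the remainder can be ignored. By Proposition~\ref{p:orders} and \eqref{e:local}, for $m\geq1$,
\[
\mI_m(N)q(0)\prec\ve^mN\;,\qquad \mI_m(s)\,\id\prec\ve^m\sqrt s\;,\qquad[\mI_m(s)\,\id]_x\prec\ve^m\;.
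\]
The derivative $\partial\mI_m(N)\,\id$ is a sum of at most $mN$ terms $\mI_i(t)(\partial\delta)\mI_{i'}(t')\,\id$ with $i+i'=m-1$. Hence it is $\prec\ve^mN$.

In $d=2$, decompose $\mI_m(N)\,\id$ in $J$ as in Lemma~\ref{l:avg}. The piece of range $CR\varrho$ is $\prec\ve^mN/\varrho$, so its seminorm for $\zm{\cdot,\cdot}$ is $\prec\ve^mN$. These bounds dispose of the higher orders.

In the remaining terms the leftmost heat kernel changes neither expectations nor $\zm{\cdot,\cdot}$. For $\Sigma$, this is because an even convolution kernel of mass zero maps $q$ to a constant. The rightmost heat kernel fixes $\id$ and adds a constant to $q$. Counting the choices of these two times produces the weights $\varpi$. By \eqref{e:Hb}, \eqref{e:girsanov} and Lemma~\ref{l:cov}, the first order terms differ from $0$, $\mu I$ and $g$ by $\lessapprox\ell^{-1}$.
\end{proof}

\subsection{Evaluation of the bubbles}

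The short-distance parts of these sums depend on the unknown kernel $\delta$, and we cannot compute them. It is enough to know that they do not depend on $N$.

\begin{lemma}\label{l:bub}
There are numbers $A_1,A_2,A_3$, independent of $N$, such that, up to errors $\prec\ve^3$, $\prec\ve^4$ and $\prec\ve^5$ respectively,
\begin{align*}
\Sigma(N)&=A_1+\sigma^2\,\frac{(d-1)\uT-\uL}{2d}\log N\;,\\
\mM(N)&=A_2-\mu\,\frac{\uL}{2d}\log N\;,\\
\mV(N)&=A_3+\frac{\pi\sigma^4}2\Big(\frac{\uT\uL}4-\frac{\zeta\uL}2\Big)\log N\;.
\end{align*}
\end{lemma}

\begin{proof}
Call a family $e(s,s')$, independent of $N$, \emph{convergent} if for every $S\geq1$ the sum of $|e|$ over $S\leq s+s'+1\leq\ell^5$ is $\lessapprox S^{-1/5}$. We use the same word for families $e(s)$. Summed against our weights, a convergent family gives a constant plus an error $\lessapprox N^{-1/5}$. The families $s^{-1}$ and $(s+s')^{-2}$, with $s,s'\geq1$, give $\log N$ plus a constant, up to $O(N^{-1/2})$. It therefore suffices to identify each summand in Lemma~\ref{l:low} up to a convergent family. We may use the constants of Lemma~\ref{l:cov} for $\bb$ in place of $\mu$ and $g$, since they differ by $\lessapprox\ell^{-1}$.

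\emph{Step 1: power counting.} Let $V,V'$ denote any of the kernels $\delta$, $\delta\delta$ and their derivatives $\partial$. Let $F,F'$ denote stationary fields that are local in the sense of Appendix~\ref{s:app}, such as $\bb$, $\delta\bb$ and their derivatives. Since $V1=0$, Taylor's formula gives for $s\geq1$
\begin{equation}\label{e:taylor}
VG_s(x,y)\lessapprox s^{-1/2}\phi_s(x-y)\;,\qquad \delta G_s(x,y)-\bb(x)\cdot\nabla G_s(x-y)\lessapprox s^{-1}\phi_s(x-y)\;.
\end{equation}
By \eqref{e:girsanov} the same holds for derivatives in $h$. So Lemma~\ref{l:tree} bounds all cumulants by sums over trees with edge weight $\mathsf c(x)\leq\langle x\rangle^{-2}$. We have $\sup_z\int\phi_s(x)\mathsf c(x-z)\ud x\lessapprox s^{-1}$.

The mean of $F$ is constant and is annihilated by $V$. Hence $\EE\,VG_sF\lessapprox s^{-3/2}$, which is convergent. In $\EE\,VG_sV'G_{s'}F$ the means of $F$ and of $V$ contribute nothing. The third cumulant is $\lessapprox(ss')^{-3/2}$ for each of the three trees, which is convergent. There remains
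\begin{equation}\label{e:middle}
\EE\,V(\bar V'G_{s+s'})F\;,\qquad \bar V'=\EE V'\;.
\end{equation}
Here we may replace $\bar V'$ by $v\cdot\nabla$, where $v$ is its first moment. The error is $\lessapprox(s+s')^{-5/2}$, which is convergent. For $V'=\delta$ we have $v=0$.

In $d=2$ we also have $\int\mathsf c\lessapprox1$, so every tree is integrable. Moreover $VG_s\lessapprox s^{-3/2}$ pointwise. In $\zm{F',VG_sF}$ all means drop out, so this is a third cumulant and is $\lessapprox s^{-3/2}$. The fourth cumulants in $\zm{W_2,W_2}$ and $\zm{W_1,W_3}$ are $\lessapprox(ss')^{-3/2}$. The part of $\zm{W_1,W_3}$ in which the middle $\delta$ is replaced by its mean is $\lessapprox(s+s')^{-5/2}$. All of these are convergent.

Terms with $s=0$ or $s'=0$ are covered by these bounds after merging the two adjacent factors. From now on $s,s'\geq1$.

\emph{Step 2: the effective covariance.} In what remains, $\Gamma$ is tested against derivatives of $G_t$, possibly multiplied by $x$, with $t=s$ or $t=s+s'$. Such an expression changes by a convergent family if we replace the spectral measure of $\Gamma$ by
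\begin{equation}\label{e:eff}
\frac{\sigma^4}4\big(\uT\Pi^\perp+\uL\Pi^\parallel\big)\frac{|\xi|^{2-d}\ud\xi}{|S^{d-1}|}\;.
\end{equation}
Indeed, Lemma~\ref{l:cov} gives $\Gamma=\mu^2\mC^{J_*}+E$ with $E\lessapprox\langle x\rangle^{-3}$. If $d\geq3$, then $\int\phi_t|E|\lessapprox t^{-3/2}$. If $d=2$, then $\hat E(\xi)-gI\lessapprox|\xi|^{1/2}$ and $\hat\Gamma\lessapprox1$. The cut-off in $\mC^{J_*}$ differs from one by at most $C(|\xi|+\ell^{-10}|\xi|^{-1})$. Since $t\leq\ell^5$, each error gains a factor $t^{-1/4}$. We will need the integrals
\[
\int_0^\infty re^{-t\sigma^2r^2/2}\ud r=\frac1{\sigma^2t}\;,\qquad\int_0^\infty r^3e^{-t\sigma^2r^2/2}\ud r=\frac2{\sigma^4t^2}\;.
\]

\emph{Step 3: the diffusivity.} We have $\delta q(y)=2y\cdot\bb(y)+F(y)$ with $F$ stationary and local. The term with $F$ is convergent, and so is the error from \eqref{e:taylor}. Thus $\EE\,\delta G_s\delta q(0)$ reduces to $-2\sum_{i,j}\int x_j\,\partial_iG_s(x)\,\Gamma_{ij}(x)\ud x$. The Fourier transform of $-x_j\partial_iG_s$ is $(I_{ij}-s\sigma^2\xi_i\xi_j)e^{-s\sigma^2|\xi|^2/2}$. By \eqref{e:eff} we obtain
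\[
\frac{\sigma^4}2\cdot\frac{(d-1)\uT+\uL-2\uL}{\sigma^2s}=\frac{\sigma^2}{2s}\big((d-1)\uT-\uL\big)\;.
\]

\emph{Step 4: the mobility.} By Step 1, the only term left is \eqref{e:middle} with $V=\delta$, $V'=\partial\delta$ and $F=\bb$. If the derivative is in direction $e_j$, then $v=\mu e_j$. The $m$-th component of this term therefore reduces to
\begin{equation}\label{e:vertex}
\mu\sum_i\int\partial_i\partial_jG_{s+s'}(x)\,\Gamma_{im}(x)\ud x\;,\quad\text{and then to}\quad-\mu\,\frac{\uL}{2d}\,\frac{I_{jm}}{(s+s')^2}\;.
\end{equation}

\emph{Step 5: the variance in $d=2$.} Only pairings of centred factors are left. In $\frac12\zm{\delta G_s\bb,\delta G_{s'}\bb}$ there are two, the parallel and the crossed bubble. Replacing $\delta G_s$ by $\bb\cdot\nabla G_s$ in either of them costs $\lessapprox s^{-1}s'^{-1/2}(s\vee s')^{-1}$, which is convergent. The same holds for $s'$. Their sum becomes
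\[
\frac12\int\Big((\xi\cdot\hat\Gamma\xi)\operatorname{tr}\hat\Gamma-|\hat\Gamma\xi|^2\Big)e^{-(s+s')\sigma^2|\xi|^2/2}\frac{\mathrm d\xi}{(2\pi)^2}\;.
\]
According to \eqref{e:eff} we insert $\hat\Gamma=\frac{\pi\sigma^4}2(\uT\Pi^\perp+\uL\Pi^\parallel)$, and obtain
\[
\frac{\pi\sigma^4}2\cdot\frac{\uL(\uT+\uL)-(\uL)^2}{4(s+s')^2}\;.
\]

In $\zm{\bb,\delta G_s\delta G_{s'}\bb}$ there are three pairings, according to the partner of the outer $\bb$. If it is the first $\delta$, the other pair has a constant expectation, which that $\delta$ annihilates. If it is the last $\bb$, the other pair is a convolution kernel of mass zero, and the term vanishes again. If it is the middle $\delta$, integrating over the position of $\bb_j$ turns this pair into a convolution kernel with mass zero and first moment $ge_j$. We are then back at \eqref{e:vertex} with $g$ in place of $\mu$, summed over $j=m$. The result is $-\frac12g\uL(s+s')^{-2}$. Since $g=\pi\sigma^4\zeta/2$, the lemma follows.
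\end{proof}

\subsection{Proof of Proposition~\ref{p:flow}}

Let $m\in\{n+1,n+2\}$, $N=T_m/T_n$ and $\bar\ell=L_m/L_n$. Suppose that $N/\bar\ell^2\in[\frac12,2]$, which is true for $m=n+1$. We claim that, up to errors $O(\ve^{10})$,
\begin{equation}\label{e:match}
\sigma_m^2=\frac N{\bar\ell^2}\,\Sigma(N)\;,\qquad \mu_m=\frac N{\bar\ell^2}\,\mM(N)\;,\qquad g_m=\frac{N^2}{\bar\ell^4}\,\mV(N)\;.
\end{equation}

Since $\Xi_m\leq2\Xi_n$, the bound \eqref{e:girsanov} and Lemma~\ref{l:cov} at scale $m$ allow us to discard the shells beyond $\ell^{10}L_n$. After that, $g_mI$ is the integral of the covariance of the drift at scale $m$.

Outside an event of probability $\ve^{p/2}$, Lemma~\ref{l:ext} applies and $B(0,\ell^6)$ contains no bad point. By (G1) and Lemma~\ref{l:ext}(iii), the stopped kernel of scale $m$ at the origin then differs negligibly from $\hP^N(0,\cdot)$. This remains true after adding a constant field of size at most $N^{-1/2}$. Both drifts have polynomial second derivatives in that field, so by \eqref{e:interp} their first derivatives differ negligibly as well.

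On the exceptional event all quantities are polynomial, and so is the volume over which covariances are integrated. The exponents do not depend on $p$. This proves \eqref{e:match} for $p$ large.

Up to the same errors, \eqref{e:match} says that
\[
D_m/D_n=\Sigma(N)/\sigma_n^2\;,\qquad w_m=4\mM(N)^2/\Sigma(N)^2\;,\qquad \zeta_m=2\mV(N)/(\pi\Sigma(N)^2)\;.
\]
For $m=n+1$, Lemma~\ref{l:low} shows that $\sigma_{n+1}^2-1$ and $\log(D_{n+1}/D_n)$ are $\prec\ve^2$. It also shows that the increments of $w$ and $\zeta$ are $\prec\ve^3$. This proves the first assertion and justifies \eqref{e:match} for $m=n+2$.

Now subtract the formulas of Lemma~\ref{l:bub} at the two values of $N$. The constants $A_i$ cancel, and the logarithms differ by $\log N_{n+1}=2\log\ell_{n+1}+O(\ve)$. Since $|\mu|\leq\ve$ and $\uT,\uL\leq\ve^2$, we obtain \eqref{e:flowD} with error $\prec\ve^3$, and \eqref{e:floww} and \eqref{e:flowz} with errors $\prec\ve^5$. Replacing the couplings of scale $n$ by those of scale $n+1$ in the main terms costs no more than that. Finally $\ve^3=\gamma^{4/3}$ and $\ve^5=\gamma^{20/9}$.\qed

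\section{Traps}\label{s:trap}

The expansion says nothing about bad regions. In this section we show that they do not hold the particle for long. Let $2^J=\ell$. We call $k$ \emph{admissible} if $k=\ell^{-1}h'(\cdot/\ell)$ with $\lip{h'}\leq3R$.

\begin{proposition}\label{p:trap}
Fix $q\geq d$, let $\lambda$ be small in terms of $q$, and assume $(\mathrm H_0),\dots,(\mathrm H_n)$. For $h=h^J+k$, consider the expected time that $Z$ spends in $B(z,14R)$ before leaving $B(z,\ell/R^2)$. Let $\mathcal O(z)$ be its supremum over starting points and admissible $k$. Then $\|\mathcal O(z)\|_{L^q}\leq\ell^{1/10}$.
\end{proposition}

The proof involves all smaller scales, so we return to the original units. We choose in turn a large power of two $M=M(d)$, a constant $K_1$, a small $\nu$, a large $H$, and finally $\lambda$. For $r\in2^\ZZ$ put
\[
\omega_r=\sum_{2^j\leq r}b_j\;,\qquad \|f\|_{(r)}=H^{-1}\lip{rf(r\,\cdot)}\;,\qquad\text{so that}\quad\|f\|_{(r/2)}\leq\tfrac12\|f\|_{(r)}\;.
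\]
Let $T(r)=r^2T_m/L_m^2$ for $L_m\leq r<L_{m+1}$, and $T(r)=r^2$ for $r<1$. For a dyadic cube $\square$ of side $r$, let $\square^j$ be its neighbourhood of width $jr$ in the maximum norm.

Consider the following properties of the diffusion with drift $\lambda(\omega_r+f)$. Each is required for all $f$ with $\|f\|_{(r)}\leq1$.
\begin{enumerate}
\item[(N1)] From every point of $\square$, each face-adjacent cube is reached before leaving $\square^1$ with probability at least $c_0$.
\item[(N2)] The mean exit time from $\square^{10}$ is at most $C_0T(r)$, from every starting point.
\item[(N3)] From every point of $\partial\square^{10}$, the probability of leaving $\square^{11M}$ before hitting $\square^1$ is at least $c_0/\log M$.
\end{enumerate}
For suitable $c_0,C_0$ depending only on $d$, each property fails with probability at most $\nu$, for all $r<L_{n+1}$. Indeed, each follows from lower bounds on the probabilities of open sets of paths, and these bounds hold for Brownian motion with room to spare. For $r\geq R_0^2$ they transfer by Proposition~\ref{p:BM} at a scale $m\leq n$. For $r<R_0^2$ they transfer by Girsanov's formula, because the rescaled drift is locally at most $\lambda^{1/2}$ with high probability.

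\subsection{The cost of crossing an annulus}

For the drift $\lambda(\omega_r+f)$, call \emph{escape} the event of leaving $\square^{11M}$ before hitting $\square^1$. Let $\mathsf n^f(\square)$ be the infimum of those $\mathsf n\geq1$ for which every continuous path from $\square^1$ to $\partial\square^{10}$ contains a point with escape probability at least $1/\mathsf n$.

A \emph{sojourn} begins on entering $\square$ and ends on leaving $\square^{10}$. By the strong Markov property, the expected number of sojourns before leaving $\square^{11M}$ is at most $\mathsf n^f(\square)$. Put
\[
\mathsf n(\square)=\sup_fe^{-K_1\|f\|_{(r)}}\,\mathsf n^f(\square)\;.
\]
This depends only on $\omega_r$ in $\square^{11M}\setminus\square^1$.

\begin{lemma}\label{l:cross}
If $K_1$ is large in terms of $M$, then $\|\mathsf n(\square)\|_{L^{100q}}\leq C\log M$, with $C=C(d)$.
\end{lemma}

\begin{proof}
Fix a power of two $m\geq1$. Call the dyadic cubes of side $r/m$ \emph{sites} and identify them with $\ZZ^d$. Two sites are $*$-adjacent if they touch. A dyadic cube $U$ of side $r'=2^ir/m\leq r$, with $i\geq0$, has \emph{weight} $2^i$. It is \emph{defective} in the following cases:
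\begin{itemize}
\item $i=0$ and (N1) fails for $U$;
\item $i\geq1$, there is a shell $b_j$ with $2^j=r'$, and $\|b_j\|_{(r')}>2^{i/2}/10$ on $U^1$.
\end{itemize}
A site is \emph{closed} if it lies in a defective cube, and \emph{open} otherwise. Suppose that $\|f\|_{(r)}\leq m/2$. Around an open site we then have $\|\omega_r-\omega_{r/m}+f\|_{(r/m)}\leq1$, so (N1) applies there to the drift $\lambda(\omega_r+f)$.

For $H$ large, a cube of weight $2^i$ is defective with probability at most $\nu^{2^i}$, by the Gaussian tails. Different levels are independent, and each level has a bounded range of dependence. So all members of a given family of total weight $\mathsf w$ are defective with probability at most $\nu^{c\mathsf w}$.

Let $C_1$ be large in terms of $M$. Let $\mathcal E_m$ be the event that every $*$-connected set of at most $C_1m$ sites which meets $\square^{12M}$ meets defective cubes of total weight at most $m/10$. There are at most $e^{C_Mm}$ such sets, and each meets at most $C_Mm$ dyadic cubes of side between $r/m$ and $r$. Hence $\PP(\mathcal E_m^c)\leq(C_M\nu^c)^m$. We claim that
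\begin{equation}\label{e:cost}
\mathsf n^f(\square)\leq e^{C_Mm}\qquad\text{on }\mathcal E_m\;,\text{ if }\|f\|_{(r)}\leq m/2\;.
\end{equation}

\emph{Finding a starting site.} Call \emph{cluster} a $*$-component of closed sites that meets $\square^{12M}$. Its diameter $\Delta$ is the number of sites along the longest side of its bounding box. It contains a chain of touching defective cubes of total weight between $\Delta$ and $2\Delta$. A chain of weight $\mathsf w$ is visited by a path of $C\mathsf w$ sites. Following a chain from $\square^{12M}$ until its weight exceeds $m/10$, we see that on $\mathcal E_m$ all clusters have $\Delta\leq m/5$.

No path from $\partial\square^5$ to $\partial\square^{10}$ is covered by the bounding boxes of the clusters. Otherwise there would be distinct clusters whose boxes touch successively and whose diameters sum to a number in $(m/10,3m/10]$. A $*$-connected set of $Cm$ sites would visit all their chains, contradicting $\mathcal E_m$. So every path from $\square^1$ to $\partial\square^{10}$ meets a site $x$ at distance at least $4r$ from $\square$ that lies in no bounding box.

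\emph{Escaping from $x$.} Take a coordinate segment from $x$ that points away from $\square$ and ends just outside $\square^{11M+3}$. Fix a coordinate plane containing it, and consider the planar $*$-components of closed sites that meet the segment. They are unions of squares, the sections of maximal defective cubes. These squares have total weight at most $m/10$. Otherwise we could add their perimeters to the segment one at a time, until the weight exceeds $m/10$, and contradict $\mathcal E_m$.

We use the following fact \cite[Lemma~2.23]{Kesten}, \cite{Timar}. For a finite $*$-connected subset of $\ZZ^2$, consider the sites that are $*$-adjacent to it and lie in the unbounded nearest-neighbour component of its complement. These sites form a nearest-neighbour connected set.

For our components these boundaries are open and have $Cm$ sites in total. None of the components encloses $x$. So we can follow the segment and go around each component along its boundary. This gives an open path of at most $C_Mm$ sites that stays away from $\square^2$ and leaves $\square^{11M}$. Applying (N1) along it proves \eqref{e:cost}.

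Let $m_*$ be the least power of two such that $\mathcal E_m$ holds for all $m\geq m_*$. By \eqref{e:cost}, $\mathsf n^f\leq\exp(C_M\max\{m_*,4\|f\|_{(r)}\})$. Take $K_1\geq4C_M$. Then $\mathsf n\leq e^{C_Mm_*}$ always, and $\mathsf n\leq c_0^{-1}\log M$ if $m_*=1$ and (N3) holds. The lemma follows for $\nu$ small.
\end{proof}

\subsection{Proof of Proposition~\ref{p:trap}}

We use cubes whose sides are powers of $M$. For the drift $\lambda(\omega_r+f)$, let $\Theta^f(\square)$ be the expected time spent in $\square$ before leaving $\square^{10}$, maximised over starting points. Put
\[
\Theta(\square)=\sup_fe^{-K_1\|f\|_{(r)}}\,\Theta^f(\square)/T(r)\;.
\]
For $r=1$ we have $\omega_r=0$, and an exponential barrier gives $\Theta^f\leq Ce^{C\lambda\|f\|_\infty}$. So $\Theta\leq C$ for unit cubes.

Let $\hat\square$ have side $Mr$, and let $\square$ range over its $M^d$ children. Let $\mathsf a(\hat\square)$ be the norm $\|\omega_{Mr}-\omega_r\|_{(r)}$ on $\hat\square^{12}$. On that set, $f_1=f+\omega_{Mr}-\omega_r$ has norm
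\[
y:=\|f_1\|_{(r)}\leq\mathsf a(\hat\square)+\|f\|_{(Mr)}/M\;.
\]
Counting sojourns gives $\Theta^f(\hat\square)\leq\sum_\square\mathsf n^{f_1}(\square)\Theta^{f_1}(\square)$.

Call a child \emph{slow} if (N2) fails for it. For any child $\square$, the number of slow children is at most
\[
\mathsf m(\square)=25^d+\#\{\text{slow children }U\text{ with }U^{10}\cap\square^1=\emptyset\}\;.
\]
If $y\leq1$, we use (N2) for the children that are not slow. If $y>1$, we bound the sum by its largest term times $M^d\leq e^{K_1y}$. Since $T(Mr)\geq M^2T(r)/2$, both cases lead to
\begin{equation}\label{e:rec}
\Theta(\hat\square)\leq\mathsf t(\hat\square)+\max_\square\mathsf x(\square)\,\Theta(\square)\;,
\end{equation}
where
\[
\mathsf t(\hat\square)=C_0e^{3K_1\mathsf a(\hat\square)}\sum_\square\mathsf n(\square)\;,\qquad \mathsf x(\square)=2M^{-2}e^{3K_1\mathsf a(\hat\square)}\,\mathsf m(\square)\,\mathsf n(\square)\;.
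\]
For $\nu$ small and $H$ large, $\mathsf m$ and $e^{4K_1\mathsf a}$ have $L^{100q}$ norms at most $C(d)$. Hence $\|\mathsf x\|_{L^{12q}}\leq CM^{-2}\log M$.

Consider nested cubes $\square_i$ of side $M^i$. The variables $\mathsf x(\square_{i'})$ with $i'\leq i-2$ depend only on the shells of range at most $M^{i-1}$, inside $\square_{i-1}^{12}$. The variable $\mathsf x(\square_i)$ sees those shells only outside $\square_i^1$. So the factors with even index are independent, and so are those with odd index.

Iterate \eqref{e:rec} down to the unit cubes. A maximum over $M^{dj}$ chains of length $j$ costs a factor $M^{dj/(4q)}\leq M^j$ in $L^{4q}$. For each chain, apply H\"older's inequality to the even factors, the odd factors and the final term. This gives
\[
\|\Theta(\square)\|_{L^{4q}}\leq C_M\sum_{j\geq0}(CM^{-1}\log M)^j\leq2C_M\;.
\]

Now let $i_0$ and $i_1$ be minimal with $M^{i_0}\geq14RL_n$ and $M^{i_1}\geq L_{n+1}/R^2$. The small ball in the proposition is covered by $3^d$ cubes $\square_{i_0}$. For each of them, the large ball lies in $\square_{i_1}^{10}$, where $\square_{i_1}$ is its ancestor.

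The drift under consideration is $\lambda(\omega_{M^{i_1}}+f)$, where $f$ consists of the remaining shells and the admissible field. On $\square_{i_1}^{12}$ we have $\|f\|_{(M^{i_1})}\leq\mathsf y$, for a variable $\mathsf y$ with Gaussian tails that does not depend on $k$. The norms $y$ at the levels $i_0,\dots,i_1-1$ sum to at most $\mathsf y+2\sum_i\mathsf a(\square_{i+1})$. Counting sojourns at each level, we bound the time spent in $\square_{i_0}$ by
\[
T(M^{i_0})\,\Theta(\square_{i_0})\,e^{2K_1\mathsf y}\prod_{i_0\leq i<i_1}e^{4K_1\mathsf a(\square_{i+1})}\,\mathsf n(\square_i)\;.
\]
Separating even and odd factors again, the $L^q$ norm of this is at most $C_{M,q}R^2T_n(C\log M)^{i_1-i_0}$. We choose $M$ so that $C\log M\leq M^{1/20}$, and the proposition follows.\qed

\section{Propagation of good points}\label{s:good}

Let $2^J=\ell$, $h=h^J$ and $N=N_n$. An external field $h'$ at scale $n+1$ corresponds to the field $h+k$ at scale $n$, where $k=\ell^{-1}h'(\cdot/\ell)$. Put $\tau=(\eta^5\ell/R)^2$, so that $\tau^{-1}\lessapprox\ell^{-2}$.

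\subsection{A sharp bound on the first order}

Proposition~\ref{p:orders} loses logarithms, so it cannot be iterated as it stands. But the true size of the first order is $\gamma^{1/2}=\ve^{9/8}$, and this makes up for the loss.

\begin{lemma}\label{l:sharp}
Outside a negligible event, the following holds on $B(0,3\ell)$. For all $F=G_\tau f$ with $\|f\|_\infty\leq1$, and all admissible $k_i=\ell^{-1}h_i'(\cdot/\ell)$,
\[
|(\hP^h)^NF-G_NF|\leq\ve^{1.1}\;,\qquad|(\hP^{h+k_1})^NF-(\hP^{h+k_2})^NF|\leq\ve^{1.1}\lip{h_1'-h_2'}\;.
\]
\end{lemma}

\begin{proof}
Write $\delta=\delta^h$ and $\bb=\delta\,\id$. Let $\ell\leq v\leq\ell^3$, and let $\Phi$ be deterministic with $|\Phi|+\sqrt v\,|\nabla\Phi|\leq\phi_v$. By Lemma~\ref{l:cov} and \eqref{e:Ha}, the variance of $\int\bb\cdot\Phi$ is at most $R^C\gamma/v$ plus an error $\lessapprox v^{-1}\ell^{-1/4}$. By Lemma~\ref{l:tree}, its cumulant of order $m\geq3$ is at most
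\[
C_m\ve^{-Cm}v^{1-m}\leq C_m(\ve^{-C}v^{-2/3})^m\;.
\]
Its mean is zero. Hence
\begin{equation}\label{e:sharp}
\int\bb\cdot\Phi\prec\sqrt{\gamma/v}\;.
\end{equation}

By \eqref{e:remainder}, the first claim reduces to a bound on $\sum_{t<N}G_t\delta G_{t'}$ in total variation, where $t'=N-1-t+\tau$. The mean of $\delta$ is even. By the choice of $\sigma$, its second moments are $\lessapprox\ell^{-1}$. So it contributes $\lessapprox\ell^{-1}$.

For the centred part, the terms with $t<\ell$ contribute $\prec\ell^{-1/2}$, by \eqref{e:local} for $t=0$ and by \eqref{e:term} otherwise. In the remaining terms replace $\delta G_{t'}$ by $\bb\cdot\nabla G_{t'}$. The error obeys \eqref{e:term} with an extra factor $\tau^{-1/2}$. For the main part, repeat the proof of \eqref{e:term} with \eqref{e:sharp} in place of Lemma~\ref{l:avg}. This gives a bound $\prec\gamma^{1/2}$ at each point. It extends to $B(0,3\ell)$ because $[\mI_1(N)F]_x\prec\ve/\ell$.

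For the second claim put $\Delta=\lip{h_1'-h_2'}$. The difference equals
\[
\sum_{t+t'=N-1}(\hP^{h+k_1})^t\,(\delta^{h+k_1}-\delta^{h+k_2})\,(\hP^{h+k_2})^{t'}F\;.
\]
By \eqref{e:delta}, \eqref{e:sandwich} and Lemma~\ref{l:ext}(i), replacing the outer factors by $G_t$ and $G_{t'}$ costs at most $CR\ve^{1.9}\Delta$. Let $\Psi_t=\nabla G_{t'}F\otimes(k_1-k_2)$. Then
\[
\sum_t\|\Psi_t\|_\infty\leq C\Delta\;,\qquad\|\Psi_t\|_\infty\lessapprox\Delta\ell^{-2}\;,\qquad\mathrm{Lip}(\Psi_t)\lessapprox\Delta\ell^{-3}\;.
\]
By \eqref{e:girsanov} and Taylor's formula, $(\delta^{h+k_1}-\delta^{h+k_2})G_{t'}F$ equals the contraction $\partial\bb:\Psi_t$, up to an error $\lessapprox\Delta\ell^{-3}$.

The terms with $t<\ell$ contribute $\lessapprox\Delta/\ell$. For the others write $G_t=G_{t-\ell}G_\ell$, and replace $G_\ell(\partial\bb:\Psi_t)$ by $(G_\ell\partial\bb):\Psi_t$. The total cost is $\lessapprox\Delta\ell^{-1/2}$. By Lemmas~\ref{l:avg} and~\ref{l:cov}, outside a negligible event we have $G_\ell\partial\bb-\mu I\lessapprox\ell^{-1/2}$ on $B(0,\ell^3)$. This event does not involve $f$ or the $k_i$. What is left is at most $C|\mu|\Delta\leq C\gamma^{1/2}\Delta$.
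\end{proof}

\subsection{Proof of Proposition~\ref{p:good}}

\emph{Step 1: the exceptional events.} The probability that $B(0,\ell^3)$ contains two bad points at distance more than $10R$ is at most $C\ell^{6d}\ve^{2p}$. By Proposition~\ref{p:trap} with $q$ large, the probability that $\mathcal O(z)>\ell^{1/5}$ for some $z\in\ZZ^d\cap B(0,2\ell^3)$ is at most $\ve^{2p}$. Discard these two events and those of Lemmas~\ref{l:ext} and~\ref{l:sharp}. Their total probability is below $\ve_{n+1}^p$.

We show that on the remaining event all points of $B(0,\ell)$ are good at scale $n+1$. Fix an admissible $k$, and write $P=P^{h+k}$ and $\hP=\hP^{h+k}$. All starting points below lie in $B(0,3\ell)$.

Lemma~\ref{l:ext}(iii) gives (G1) at scale $n+1$. So the stopped kernel of that scale differs negligibly from $P^N$.

\emph{Step 2: visits to the bad region.} There is a ball $B^*=B(z,12R)$ with $z\in\ZZ^d$ outside which $\chi=1$ on $B(0,\ell^3-1)$. Apply (G1) at the exit from $B^*$. It shows that $Z$, started in $B^*$, stays in $B(z,14R)$ for unit time, up to a negligible probability. In particular we may ignore paths that leave $B(0,\ell^3/2)$ before time $N$.

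After leaving $B(z,\ell/R^2)$, the process needs time at least $c\ell^2/R^4$ to return to $B(z,14R)$ with probability at least $1/2$, by Lemma~\ref{l:ext}(iii). So the expected number of returns is at most $CR^4$, and
\begin{equation}\label{e:visits}
\sum_{t<N}P^t(x,B^*)\leq CR^4\,\mathcal O(z)+1\leq\ell^{1/4}\;.
\end{equation}
Outside $B^*$ the kernel $P-\hP$ is negligible. Inside, it has mass zero and, up to a negligible error, range $CR$. Duhamel's formula therefore gives, for $s\leq N$ and $\|f\|_\infty\leq1$, and up to a negligible error,
\begin{equation}\label{e:heal}
|P^sf(x)-\hP^sf(x)|\leq CR\sum_{t<s}P^t(x,B^*)\sup_{|y-z|\leq CR}[\hP^{s-1-t}f]_y\;.
\end{equation}

\emph{Step 3: smooth test functions.} Let $F=G_\tau f$. By Lemma~\ref{l:ext}(iii), $\hP^s$ has range $R^3\sqrt s$ up to a negligible error. Subtracting a constant from $F$ and using Lemma~\ref{l:ext}(i), we get $[\hP^sF]_y\lessapprox\ell^{-1}$. By \eqref{e:visits} and \eqref{e:heal},
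\begin{equation}\label{e:smooth}
P^NF(x)-\hP^NF(x)\lessapprox\ell^{-3/4}\;.
\end{equation}

\emph{Step 4: nearby starting points.} For any $f$ with $\|f\|_\infty\leq1$, we have $[\hP^sf]_y\leq C\eta^{-1}(s\vee1)^{-1/2}$. Insert this in \eqref{e:heal} and average over $s\in[N/2,N]$. By \eqref{e:visits} the average is $\lessapprox\ell^{-3/4}$. So for any two points $x,x'$ there is an $s$ in this range at which $P^s$ and $\hP^s$ differ by $\lessapprox\ell^{-3/4}$ in total variation, from both points.

If $|x-x'|\leq\eta^5\ell$, the same seminorm bound gives $\|\hP^s(x,\cdot)-\hP^s(x',\cdot)\|_{\rm TV}\leq C\eta^4$. A Markov kernel does not increase total variation distances. Hence
\begin{equation}\label{e:near}
\|P^N(x,\cdot)-P^N(x',\cdot)\|_{\rm TV}\leq C\eta^4\;.
\end{equation}

\emph{Step 5: conclusion.} Let $f$ have norm at most one at scale $n+1$, and put $F=G_\tau f$. Then $\|f-F\|_\infty\leq2\eta$. By Proposition~\ref{p:flow}, $G_N$ is within $C\ve^{3/2}$ of the Gaussian kernel of scale $n+1$ in total variation.

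Lemma~\ref{l:sharp} and \eqref{e:smooth} now bound the difference in (G2), applied to $f$, by $CR\ve^{1.1}$. By \eqref{e:near}, the short-distance part of its seminorm is at most $C\eta^3$. This proves (G2).

For (G3) we use the same estimates, but bound the contribution of $f-F$ by \eqref{e:girsanov}. In the norms of scale $n+1$ we get
\begin{equation}\label{e:almost}
\kn{Q^{h_1'}-Q^{h_2'}}_{1,x}\leq C\ve^{1.1}\lip{h_1'-h_2'}+C\eta^3\;,\qquad\lip{h_i'}\leq3R\;.
\end{equation}
In these norms the second derivative of $Q^{h'}$ is at most $C\eta^{-1}\Xi^2$. So \eqref{e:interp} with $t=\eta^2$ bounds the first derivative, for $\lip{h'}\leq R_{n+1}$, by
\[
C(\ve^{1.1}+\eta+\eta\,\Xi^2)\leq\ve_{n+1}\;.
\]
This is (G3).

\emph{Step 6: scale zero.} Here $Z$ is a Brownian motion with a drift of size at most $3\lambda R$, and (G1) is clear. Duhamel's formula gives $\|\nabla P^hf\|_\infty\leq C\|f\|_\infty$, which replaces \eqref{e:near}. Since $\Xi_0=\lambda=\ve_0^{9/8}$, the bound \eqref{e:girsanov} then gives (G2) and \eqref{e:almost}. Property (G3) follows as in Step 5. So every point is good at scale zero.\qed

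\appendix

\section{Cumulants of local functionals}\label{s:app}

Fix a scale with $\Xi\leq2\ve^{-a}$. A real function of $(\omega,h)$ is \emph{local at $x$ with bound $S$} if it depends only on $(\omega,h)$ in $B(x,CR)$ and, for every $j\geq0$, its $j$-th derivative in $h$ is bounded by $C_jS\ve^{-aj}$. Derivatives are taken with respect to the supremum norm. Put $\mathsf c(x)=\langle x\rangle^{-2}\mathbf 1\{|x|\leq2^J+CR\}$.

\begin{lemma}\label{l:tree}
Let $m\geq2$ and let $F_i$ be local at $x_i$ with bound $S_i$. At $h=h^J$, the joint cumulant of $F_1,\dots,F_m$ is bounded by
\[
C_m\,\ve^{-Cm}\prod_iS_i\,\sum_{\mathcal T}\prod_{\{i,j\}\in\mathcal T}\mathsf c(x_i-x_j)\;,
\]
where $\mathcal T$ runs over the trees on $\{1,\dots,m\}$ and $C$ depends only on $d$ and $a$.
\end{lemma}

\begin{proof}
Suppose first that the $F_i$ depend on $h$ alone. The tree formula of Brydges and Kennedy \cite{BrK,AR} states that the joint cumulant of smooth functions of a Gaussian vector, with bounded derivatives, equals
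\begin{equation}\label{e:BK}
\sum_{\mathcal T}\int_{[0,1]^{\mathcal T}}\EE_t\Big[\prod_{\{i,j\}\in\mathcal T}\Delta_{ij}\prod_iF_i(h_i)\Big]\ud t\;.
\end{equation}
Under $\EE_t$ the $h_i$ are jointly Gaussian copies of $h$. Their cross-covariances are multiplied by the minimum of $t$ along the path from $i$ to $j$ in $\mathcal T$. The operator $\Delta_{ij}$ contracts a derivative in $h_i$ and one in $h_j$ with the covariance. The formula extends to our smooth fields by finite-dimensional approximation.

On the product of the two balls, expand $\mC^J(y-y')$ in a Fourier series after a smooth cut-off. By \eqref{e:decay}, this is a sum of products of functions bounded by one, with coefficients of total mass at most $R^C\mathsf c(x_i-x_j)$. A tree uses $2(m-1)$ derivatives, and the bound follows.

In general, condition on $h$. The cumulant is a sum, over partitions of $\{1,\dots,m\}$, of joint cumulants of the conditional cumulants of the blocks. Since $\omega$ has range one, the conditional cumulant of a block vanishes unless its points are within distance $C_mR$ of each other. In that case it is a local function of $h$, and the first case applies.
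\end{proof}

\begin{lemma}\label{l:cov}
Let $\bb$ be the drift of $Q^h$ or of $\hP^h$, at $h=h^J$ with $J\leq\infty$. Let $\Gamma^J$ be its covariance, and put $\mu^JI=\EE\,\partial\bb(0)$ and $E^J=\Gamma^J-(\mu^J)^2\mC^J$. Then
\[
E^J(x)\lessapprox\langle x\rangle^{-3}\;,\qquad\mu^J-\mu^\infty\lessapprox2^{-J}\;.
\]
If $d=2$, then $\int E^J-\int E^\infty\lessapprox2^{-J/3}$, and $\int E^J=\int\Gamma^J\geq0$ for $J<\infty$. Under \eqref{e:Hb}, the values of $\mu^\infty$ and of $\int E^\infty$ for the two kernels differ by $\lessapprox\ve^{p/3}$. Finally, $g_0=o(\lambda^2)$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
For the first bound we may assume $|x|\geq10R$. Then $\bb(x)$ and $\bb(0)$ are independent given $h$, and we apply \eqref{e:BK} with $m=2$ to their conditional means. Since $\frac{\mathrm d}{\mathrm dt}\EE_t=\EE_t\Delta_{12}$, replacing $\EE_t$ by $\EE_0$ costs $\lessapprox\langle x\rangle^{-4}$. By \eqref{e:decay}, replacing $\mC^J(y-y')$ by the constant $\mC^J(x)$ on the two balls costs $\lessapprox\langle x\rangle^{-3}$. What remains is $(\mu^J)^2\mC^J(x)$.

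By \eqref{e:girsanov}, passing from $J$ to $\infty$ changes $\mu^J$ and each value of $E^J$ by $\lessapprox2^{-J}$. Inserting $\chi$ changes them by $\lessapprox\ve^p$. The integrated statements follow from $\int_{\RR^2}\min\{t,\langle x\rangle^{-3}\}\ud x\leq Ct^{1/3}$ and $\int\mC^J=0$.

At scale zero in $d=2$, split $\bb$ into its projection onto the first Wiener chaos of $h^J$ and a remainder. The projection is a convolution of $h^J$ with a compactly supported kernel, so its covariance has integral zero. Since $\Xi=\lambda$, the second-order term of \eqref{e:BK} bounds the covariance of the remainder by $R^C\lambda^4\langle x\rangle^{-4}$. Hence $g_0\leq R^C\lambda^4$.
\end{proof}

\end{document}
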